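\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}\newcommand{\Tt}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vc}{\vec{c}}\newcommand{\vx}{\vec{x}}\newcommand{\vz}{\vec{z}}
\newcommand{\ra}{\rightarrow}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MF}{MF}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{sp}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Imm}{Im}

\newtheorem*{Thm-A}{Theorem A}
\newtheorem*{Lemma-B}{Lemma B}
\newtheorem*{Thm-C}{Theorem C}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
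\numberwithin{equation}{section}

\begin{document}
\title[Flags and the size of matrix factorizations]
{Flags of submodules and\\ the size of matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13C14, 14J17. Secondary: 14F08, 16G50}

\begin{abstract}
Buchweitz, Greuel and Schreyer conjectured in 1987 that the size of a
matrix factorization grows exponentially with the codimension of the
singular locus. We prove exponential growth for all cubic and all
quartic forms in characteristic different from $2$ and $3$. The
factorizations need not be graded, and arbitrary terms of higher order
may be added to the form. For a smooth cubic in $n$ variables, every
non-trivial factorization has size at least $\frac12\,3^{n/4}$. The base
of the exponential is smaller than the conjectured one, which we reach
for the cubic with indeterminate coefficients.

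The proof starts from the description, due to Kussin, Lenzing and
Meltzer, of graded Cohen-Macaulay modules by flags of submodules. The
rotation of flags leads to a stability condition, and we show that the
mass of a factorization is a lower bound for its total rank.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(Q,\mm)$ be a regular local ring of dimension $n$ with residue
field $k$, and let $0\neq f\in\mm^2$. A \emph{matrix factorization} of
$f$ of \emph{size} $r$ is a pair of $r\times r$ matrices over $Q$ with
$\alpha\beta=\beta\alpha=f\cdot 1$. It is \emph{trivial} if it is a
direct sum of copies of $(1,f)$ and $(f,1)$. By Eisenbud~\cite{Ei} these
pairs describe the maximal Cohen-Macaulay modules over $Q/(f)$.
Buchweitz, Greuel and Schreyer~\cite{BGS} conjectured that for an
isolated singularity each non-trivial factorization satisfies
\begin{equation}\label{eq:BGS}
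2r\geq 2^{\lceil n/2\rceil}.
\end{equation}
For a non-isolated singularity, $n$ is to be replaced by the codimension
of the singular locus in $\operatorname{Spec}Q$.

For quadrics the conjecture follows from the theory of Clifford
modules~\cite{Kn,BEH}. Erman~\cite{Er} proved it for a generic form of
given degree and strength in sufficiently many variables; such a form
has a large singular locus. For isolated singularities of order at least
three much less is known. A theorem of Bruns~\cite{Bru} gives a bound
which is linear in $n$, and there are splitting theorems for bundles of
small rank, see for instance~\cite{MRR}. We refer to~\cite{BES,BW} for
connections with complexity theory and sheaf cohomology. As far as we
know, it has been open whether the minimal size for smooth cubics grows
faster than every polynomial in $n$. We settle the question of
exponential growth for cubics and quartics.

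Suppose that $f$ has order $d$, and let $W\in S=k[x_1,\dots,x_n]$ be its
initial form in the associated graded ring of $Q$. We write $c(W)$ for
the height of the ideal generated by the partial derivatives of $W$.
Thus $c(W)=n$ if $W$ defines a smooth projective hypersurface and $d$ is
invertible in $k$.

\begin{Thm-A}
Assume that $f$ has order $d\in\{3,4\}$ and that
$\operatorname{char}k\neq2,3$. Then the size $r$ of each non-trivial
matrix factorization of $f$ satisfies
$$
2r\ \geq\ \Bigl(2\sin\frac{\pi}{d}\Bigr)^{\lceil c(W)/2\rceil}.
$$
\end{Thm-A}

The base is $\sqrt3$ for cubics and $\sqrt2$ for quartics, while for
$d=2$ the same expression gives~\eqref{eq:BGS}. For a smooth cubic in
$40$ variables we get $2r\geq 3^{10}=59049$. We stress that the full
conjecture is not proved here: we obtain the base $2$ only in the cases
of Corollary~\ref{cor:generic}, and we have no result for $d\geq5$.

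Put $\zeta=e^{2\pi i/d}$. To a graded matrix factorization
$X=(X_0\ra X_1\ra X_0(d))$ of $W$ with $X_0=\bigoplus S(a_j)$ and
$X_1=\bigoplus S(b_j)$ one attaches the number
$$
Z(X)=\sum_j\zeta^{a_j}-\sum_j\zeta^{b_j}.
$$
A Hilbert series argument in the manner of~\cite{AB} shows that $Z(X)$
is divisible by a high power of $1-\zeta$. This bounds the size of $X$
if $Z(X)\neq0$. The difficulty is that $Z(X)$ may vanish, and that it is
not defined for an ungraded factorization. We overcome this by
decomposing factorizations into pieces on which $Z$ cannot vanish.

The decomposition comes from an idea of Kussin, Lenzing and
Meltzer~\cite{KLM}. They identify the stable category of graded
Cohen-Macaulay modules over $x_1^2+x_2^3+x_3^p$ with a stable category
of pairs formed by a module and a submodule. In this way the grading
group acts on such pairs. More generally, adding a term $z^d$ to a form
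amounts to passing to flags of length $d-1$, and the degree shift by $z$
rotates the flags; compare~\cite{Tr,CDR}. We attach the subquotients of
a flag to the vertices of a polygon and deform this polygon until it is
regular. The outcome is the following.

\begin{Lemma-B}
Let $W\neq0$ be a form of degree $d\in\{3,4\}$, and
$\operatorname{char}k\neq2,3$. The homotopy category of graded matrix
factorizations of $W$ has a stability condition with central charge $Z$
for which the degree shift raises all phases by $2/d$.
\end{Lemma-B}

Such stability conditions are said to be of \emph{Gepner type}. They
were conjectured by Toda~\cite{To}, following Walcher~\cite{Wa}. For
smooth complex hypersurfaces of any degree they have been constructed by
Aravena, Liu and Tevelev~\cite{ALT}, see also~\cite{OAI,Wu}. Lemma~B is
only a tool for us, and we include a proof since we need singular forms
and other base fields. The central charges attached to polygons are
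those proposed by Haiden, Katzarkov and Simpson~\cite{HKS}. The passage
to linear sections follows the strategy of Polishchuk~\cite{Po} and
Li~\cite{Li}.

The new point is a comparison between stability and size. The total rank
of a factorization can be smaller than the sum of the total ranks of its
semistable factors. We show that it is never smaller than the sum of the
numbers $|Z|$ for these factors. On the Rees algebra of $Q$ this
inequality yields our second main result, from which Theorem~A follows.

\begin{Thm-C}
Let $f$ be as in Theorem~A. If $f$ has a non-trivial matrix
factorization of size $r$, then its initial form $W$ has a graded matrix
factorization $X$ with $0<|Z(X)|\leq 2r$.
\end{Thm-C}

Section~\ref{sect:basics} fixes the notation for factorizations and
stability conditions. Flags are studied in Section~\ref{sect:flags}, and
the three statements above are proved in Section~\ref{sect:proofs}.
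Section~\ref{sect:applications} draws consequences for Cohen-Macaulay
modules, vector bundles and Betti numbers. Appendix~\ref{sect:appendix}
contains a lifting criterion for slicings which is used three times.

\section{Definitions and basic properties}\label{sect:basics}

Throughout, $d\in\{3,4\}$, $q=2/d$ and $\zeta=e^{\pi iq}$. The ring
$\ZZ[\zeta]$ is a lattice in $\CC$, its non-zero elements have absolute
value at least one, and $|1-\zeta|=2\sin(\pi/d)$.

\subsection*{Factorizations}
Let $T$ be a commutative noetherian ring graded by an abelian group
$\LL$. We assume that $T$ has a unique maximal homogeneous ideal, and
that this ideal is generated by a homogeneous regular sequence. Let
$W\in T$ have degree $\vc$. A \emph{factorization} of $W$ is a diagram
$$
M=\bigl(M_0\xrightarrow{\alpha}M_1\xrightarrow{\beta}M_0(\vc)\bigr)
$$
of finitely generated graded modules such that both compositions are
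multiplication by $W$. It is a \emph{matrix factorization} if $M_0$ and
$M_1$ are free. The homotopy category $\MF^\LL(T,W)$ of matrix
factorizations is triangulated, with
$M[1]=(M_1\ra M_0(\vc)\ra M_1(\vc))$, see~\cite{Or}.

Each factorization $M$ is a quotient of a matrix factorization, so it
has a finite resolution by matrix factorizations. The total object of
the resolution represents the functor sending $E\in\MF^\LL(T,W)$ to the
group of homotopy classes of maps $E\ra M$. In this way \emph{we regard
each factorization as an object of $\MF^\LL(T,W)$}. Short exact
sequences then give triangles. In particular, if a homogeneous element
$x$ is regular on $M$, then $M/xM$ is the cone of multiplication by $x$.

\begin{lemma}\label{lem:divisor}
Let $x$, of degree $\vx$, be a member of a regular sequence as above.
The functor $\sigma^*\colon\MF^\LL(T,W)\ra\MF^\LL(T/xT,W)$,
$E\mapsto E/xE$, has a right adjoint $\sigma_*$, given by restriction of
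scalars. The counit fits into a triangle
$$
X(-\vx)[1]\ra\sigma^*\sigma_*X\ra X\ra X(-\vx)[2].
$$
\end{lemma}
\begin{proof}
The adjunction is clear from the above. Choose an exact sequence
$0\ra P'\ra P\ra X\ra0$ with $P$ free over $T$. Then $P'$ is free, and
$\sigma_*X=\cone(P'\ra P)$. The triangle comes from the exact sequence
$0\ra X(-\vx)\ra P'/xP'\ra P/xP\ra X\ra0$.
\end{proof}

\subsection*{Charges}
Now let $T=S=k[x_1,\dots,x_n]$. We assume given a homomorphism
$\delta\colon\LL\ra\ZZ$ which sends the degree of each variable to $1$
and $\vc$ to $d$. For a matrix factorization $X$ we give a summand
$S(\vx)$ of $X_0$ the \emph{charge} $q\delta(\vx)$, and a summand
$S(\vx)$ of $X_1$ the charge $q\delta(\vx)-1$. We put
$Z(X)=\sum e^{\pi iu}$, where $u$ runs through the charges with their
multiplicities. This function is additive on triangles, and it satisfies
$Z(X(\vx))=\zeta^{\delta(\vx)}Z(X)$.

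Each object $X$ is isomorphic to a \emph{reduced} matrix factorization,
one whose entries lie in $(x_1,\dots,x_n)$. The set of charges of the
latter is the \emph{spectrum} $\spec X$. It can be read off from the
cohomology of $X\otimes_Sk$, and it is empty only for $X=0$. A morphism
does not lower charges, and $\alpha$ and $\beta$ lower them by at most
one. Hence the following holds.
\begin{enumerate}
\item[(S1)] For a triangle $X'\ra X\ra X''\ra$ we have
$\spec X\subseteq\spec X'\cup\spec X''$.
\item[(S2)] If each member of $\spec X$ exceeds each member of
$\spec Y$, then $\Hom(X,Y)=0$.
\item[(S3)] If $\spec X$ does not meet $[u,u+1]$, there is a triangle
$X'\ra X\ra X''\ra$ such that $\spec X'$ and $\spec X''$ are the parts
of $\spec X$ above and below $u$, respectively.
\end{enumerate}

\subsection*{Stability conditions}
We follow Bridgeland~\cite{Br}. A \emph{slicing} $\Pp$ of a triangulated
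category consists of full additive subcategories $\Pp(\phi)$,
$\phi\in\RR$, whose objects are called \emph{semistable}. One requires
$\Pp(\phi+1)=\Pp(\phi)[1]$ and $\Hom(\Pp(\phi),\Pp(\psi))=0$ for
$\phi>\psi$. Moreover, each object $E$ must have a finite filtration
with non-zero factors $E_\phi\in\Pp(\phi)$, ordered by decreasing
$\phi$. We call these the \emph{HN factors} of $E$, and the numbers
$\phi$ which occur the \emph{phases} of $E$. The objects with all phases
in an interval $I$ form the extension-closed subcategory $\Pp(I)$.
A \emph{stability condition} is a pair $(Z,\Pp)$, where $Z$ is additive
on triangles and $Z(E)\in\RR_{>0}e^{\pi i\phi}$ for
$0\neq E\in\Pp(\phi)$. The \emph{mass} of $E$ is
$m(E)=\sum_\phi|Z(E_\phi)|$.

Each $\Pp(s,s+1]$ is the heart of a t-structure, whose cohomology
functor we denote by $H_s$. On this heart
$\ell_s(A)=\Imm(e^{-\pi is}Z(A))$ is additive and non-negative. Let
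$w(v)=\sin\pi v$ for $0\leq v\leq1$, and $w(v)=0$ otherwise. Then
$h_s(E):=\ell_s(H_sE)$ satisfies
\begin{equation}\label{eq:crofton}
h_s(E)=\sum_\phi|Z(E_\phi)|\,w(\phi-s),\qquad
\int_\RR h_s(E)\,ds=\frac2\pi\,m(E).
\end{equation}
The long exact cohomology sequence gives the known inequality
$m(E)\leq m(E')+m(E'')$ for a triangle $E'\ra E\ra E''\ra$,
compare~\cite{Ik}.

The \emph{distance} of two slicings is the infimum of all $\eta$ with
$\Pp'(\phi)\subseteq\Pp[\phi-\eta,\phi+\eta]$ for each $\phi$. It is
symmetric~\cite[Lemma~6.1]{Br}. We need two further results.
\begin{enumerate}
\item[(B1)] Two stability conditions with the same central charge, whose
slicings have distance $<1$, are equal~\cite[Lemma~6.4]{Br}.
\item[(B2)] Assume that $|Z|$ is bounded away from zero on the non-zero
semistable objects of $(Z,\Pp)$. Let $0<\eta<1/8$, and let $Z'$ be an
additive function with $|Z'(E)-Z(E)|<\sin(\pi\eta)|Z(E)|$ for these
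objects. Then there is a stability condition $(Z',\Pp')$ such that
$\Pp$ and $\Pp'$ have distance $<\eta$.
\end{enumerate}
The second one is~\cite[Theorem~7.1]{Br}; our assumption implies that
$\Pp(I)$ has finite length for each interval $I$ of length $<1$.

A slicing of $\MF^\LL(S,W)$ is \emph{tight} if there is a constant $C$
with $\spec X\subseteq[\phi-C,\phi+C]$ for all $\phi$ and all
$X\in\Pp(\phi)$. By a \emph{Gepner slicing} we mean a tight slicing
which forms a stability condition with the function $Z$ defined by the
charges, and which satisfies $\Pp(\phi)(\vx)=\Pp(\phi+q\delta(\vx))$ for
all $\vx\in\LL$.

\section{Flags and polygons}\label{sect:flags}

Let $\Cc=\MF^\LL(S,W)$. We put
$\LL'=(\LL\oplus\ZZ\vz)/(d\vz-\vc)$ and $\delta(\vz)=1$, and we consider
$\Dd=\MF^{\LL'}(S[z],W-z^d)$. The aim of this section is the following
result.

\begin{proposition}\label{prop:add}
If $\Cc$ has a Gepner slicing, then so has $\Dd$.
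\end{proposition}

A \emph{$p$-flag} $M$ is a sequence of maps $M_j\ra M_{j+1}$,
$j\in\ZZ$, between finitely generated free $\LL$-graded $S$-modules. We
require that raising the index by $p$ is the degree shift by $\vc$, and
that each composition $M_j\ra M_{j+p}$ is multiplication by $W$. For
$W\neq0$ this yields the flag of Cohen-Macaulay modules
$M_1/M_0\subseteq\dots\subseteq M_{p-1}/M_0$. For $p=3$ we obtain a
module with a submodule, as in~\cite{KLM}.

If $z$ acts by the given maps, a $p$-flag is the same as a graded
maximal Cohen-Macaulay module over $S[z]/(W-z^p)$. So the $p$-flags form
a Frobenius category $\Ff_p$. Its projective objects are the sums of
\emph{trivial} flags, those whose maps are invertible outside one
residue class modulo $p$. The stable category of $\Ff_2$ is $\Cc$. The
stable category of $\Ff_d$ is $\Dd$ by Eisenbud's
theorem~\cite{Ei,Or}. Explicitly, if $z_M$ denotes the action of $z$ on
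the module $M$, the corresponding factorization has first map
$$
z_M-z\colon\ S[z]\otimes_SM\ra S[z]\otimes_SM(\vz).
$$
The degree shift by $\vz$ is the rotation $M(\vz)_j=M_{j+1}$.

For $a<b<a+d$ let $\eps_{ab}M=(M_a\ra M_b\ra M_{a+d})$. For $X\in\Cc$
let $\iota_{ab}X$ be the $d$-flag which equals $X_1$ for $a<j\leq b$ and
$X_0(\vc)$ for $b<j\leq a+d$, its maps being $\alpha$, $\beta$ and
identities. These functors are exact and preserve trivial flags. They
therefore induce exact functors between $\Cc$ and $\Dd$. We abbreviate
$\rho_j=\eps_{j,j+1}$ and $\eps_j=\eps_{0j}$, and we put
$\eps_0=\eps_d=0$. Reducing the above factorization modulo $z$ gives
$\bigoplus_{j=0}^{d-1}(\rho_jM)(-j\vz)$, whence
\begin{equation}\label{eq:spec}
\spec M=\bigcup_{j=0}^{d-1}(\spec\rho_jM-qj),\qquad
Z(M)=\sum_{j=0}^{d-1}\zeta^{-j}Z(\rho_jM).
\end{equation}

\begin{lemma}\label{lem:flags}
The following holds in the stable categories.
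\begin{enumerate}
\item[(i)] The functor $\eps_{ab}$ has the left adjoint
$\iota_{b-1,a+d-1}$ and the right adjoint $\iota_{ab}$.
\item[(ii)] We have $\rho_a\iota_{ab}X=X$, and $\rho_j\iota_{ab}X=0$ for
$j\not\equiv a,b$ modulo $d$. Further
$\iota_{ab}X\cong\iota_{b,a+d}X[1]$ and
$(\iota_{ab}X)(\vz)=\iota_{a-1,b-1}X$. If $0\leq a<b<d$, then
$\eps_j\iota_{ab}X$ equals $X$ for $a<j\leq b$ and is zero otherwise.
\item[(iii)] There are triangles $\eps_jM\ra\eps_{j+1}M\ra\rho_jM\ra$
for $0\leq j<d$. In particular $\sum_{j=0}^{d-1}Z(\rho_jM)=0$.
\item[(iv)] Each $M$ is an iterated extension of the objects
$\iota_{a,d-1}\rho_aM$, $0\leq a\leq d-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The adjunctions hold already between $\Ff_2$ and $\Ff_d$, and (ii) is
immediate from the definitions. Let $u,v\colon\ZZ\ra\ZZ$ be monotone
maps which increase by $d$ when the argument increases by $p$. Writing
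$(u^*M)_j=M_{u(j)}$, we have a termwise split sequence of $p$-flags
$$
0\ra\min(u,v)^*M\ra u^*M\oplus v^*M\ra\max(u,v)^*M\ra0.
$$
For (iii) take $p=2$, $u(0)=0$, $u(1)=j+1$ and $v(0)=v(1)=j$. For (iv)
take $p=d$, and put $u_a(j)=\min(j,a)$ and $v(j)=a$ for $0\leq j<d$.
Since $v^*M$ is trivial, the choice $u=u_{a+1}$ gives a triangle
$u_a^*M\ra u_{a+1}^*M\ra\iota_{a,d-1}\rho_aM\ra$. Finally, $u_0^*M$ is
trivial and $u_{d-1}^*M=M$.
\end{proof}

From now on we fix a Gepner slicing $\Pp$ of $\Cc$. A \emph{polygon}
$\theta$ is a strictly increasing sequence of real numbers with
$\theta_{j+d}=\theta_j+2$. We think of the points $e^{-\pi i\theta_j}$
as its vertices. We put
$$
g(\theta)=\min_j(\theta_{j+1}-\theta_j),\qquad
\gamma_{ab}=\frac{1-\theta_a-\theta_b}2,\qquad
Z_\theta(M)=\sum_{j=0}^{d-1}e^{-\pi i\theta_j}Z(\rho_jM).
$$
If $\rho_jM=0$ for all $j\not\equiv a,b$, then
Lemma~\ref{lem:flags}(iii) gives
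\begin{equation}\label{eq:chord}
Z_\theta(M)=(e^{-\pi i\theta_a}-e^{-\pi i\theta_b})\,Z(\rho_aM),
\end{equation}
where the first factor lies in $\RR_{>0}e^{\pi i\gamma_{ab}}$. We call a
slicing $\Qq$ of $\Dd$ \emph{adapted} to $\theta$ if $(Z_\theta,\Qq)$ is
a stability condition and
$\iota_{ab}\Pp(\psi)\subseteq\Qq(\psi+\gamma_{ab})$ for all $a,b,\psi$.
By Lemma~\ref{lem:flags}(ii) it suffices to check this for
$0\leq a<b<d$.

\begin{lemma}\label{lem:estimate}
Let $\Qq$ be adapted to $\theta$. Put $g=g(\theta)$ and $h=(1-g)/2$.
Then each $M\in\Qq(\phi)$ satisfies
$$
\rho_jM\in\Pp[\phi+\theta_j-h,\ \phi+\theta_j+h],\qquad
|Z_\theta(M)|\geq\sin\frac{\pi g}2\,\sum_{j=0}^{d-1}m(\rho_jM).
$$
Moreover, $\Qq$ is the only slicing adapted to $\theta$.
\end{lemma}
\begin{proof}
Let $X\in\Pp(\psi)$. Then $\Hom(\rho_jM,X)=\Hom(M,\iota_{j,j+1}X)$
vanishes for $\psi+\gamma_{j,j+1}<\phi$, hence for
$\psi<\phi+\theta_j-h$. Likewise
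$\Hom(X,\rho_jM)=\Hom(\iota_{j,j+d-1}X,M)$ vanishes for
$\psi>\phi+\theta_j+h$. This is the first assertion. The second follows
by taking the real part of $e^{-\pi i\phi}Z_\theta(M)$.

Let $\Qq'$ also be adapted to $\theta$. We have
$|\theta_a+\gamma_{ab}|\leq h$ for all $a<b<a+d$. Thus each
$\iota_{a,d-1}\rho_aM$ lies in $\Qq'[\phi-2h,\phi+2h]$, and by
Lemma~\ref{lem:flags}(iv) so does $M$. Since $2h<1$, (B1) gives
$\Qq=\Qq'$.
\end{proof}

For $0<\lambda\leq q$ let $\theta^\lambda$ be the polygon with
$\theta_j^\lambda=\lambda j$ for $0\leq j<d$. It satisfies
$g(\theta^\lambda)=\lambda$.

\begin{lemma}\label{lem:start}
For small $\lambda$ there is a slicing adapted to $\theta^\lambda$.
\end{lemma}
\begin{proof}
\underline{Step 1:} Consider
$F=(\eps_1,\dots,\eps_{d-1})\colon\Dd\ra\Cc^{d-1}$. Its left adjoint $G$
sends $(X_j)$ to $\bigoplus_j\iota_{j-1,d-1}X_j$. The $l$th component of
the unit is the inclusion of $X_l$ into $\bigoplus_{j\leq l}X_j$. So
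condition (b) of Proposition~\ref{prop:lift} holds. Condition (a)
follows from~\eqref{eq:spec}, Lemma~\ref{lem:flags}(iii) and (S1). Hence
$$
\Qq^0(\phi)=\{M\mid\eps_jM\in\Pp(\phi)\text{ for all }j\}
$$
is a slicing. Put
$Z^\lambda(M)=\sum_{j=1}^{d-1}e^{-\pi i\lambda(j-1/2)}Z(\eps_jM)$. Then
$(Z^0,\Qq^0)$ is a stability condition, and its non-zero semistable
objects satisfy $|Z^0(M)|=\sum_j|Z(\eps_jM)|\geq1$. For small $\lambda$,
(B2) yields a stability condition $(Z^\lambda,\Qq^\lambda)$ such that
$\Qq^\lambda$ has distance $<1/10$ from $\Qq^0$.

\underline{Step 2:} Let $0\neq X\in\Pp(\psi)$ and $0\leq a<b<d$. We
claim that $M=\iota_{ab}X\in\Qq^0(\psi)$ is semistable for
$\Qq^\lambda$. Otherwise its first HN factor $A$ gives a triangle
$A\ra M\ra B\ra$ with $\Imm(Z^\lambda(A)/Z^\lambda(M))>0$. The objects
$\eps_jA$ and $\eps_jB$ lie in the heart
$\Pp(\psi-\frac12,\psi+\frac12]$. Therefore $\eps_jA=0$ unless
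$a<j\leq b$, and in this heart we have a chain of subobjects
$\eps_{a+1}A\subseteq\dots\subseteq\eps_bA\subseteq X$.

Write $Z(\eps_jA)/Z(X)=\xi_j+i\eta_j$. The $\xi_j$ increase weakly with
$j$, and $\eta_j\leq0$ because $X$ is semistable. Put
$u_j=\lambda(j-\frac{a+b+1}2)$. As $Z^\lambda(M)$ is a positive multiple
of $e^{-\pi i\lambda(a+b)/2}Z(X)$, the above imaginary part is a
positive multiple of
$$
\sum_{a<j\leq b}\eta_j\cos\pi u_j-\sum_{a<j\leq b}\xi_j\sin\pi u_j.
$$
The first sum is $\leq0$. Pairing $j$ with $a+b+1-j$ shows that the
second sum is $\geq0$. This contradiction proves the claim, and the
phase of $M$ is $\psi-\lambda(a+b)/2$.

By Lemma~\ref{lem:flags}(iii) we have
$Z_{\theta^\lambda}=2i\sin(\pi\lambda/2)\,Z^\lambda$. Raising all phases
of $\Qq^\lambda$ by $1/2$ thus gives an adapted slicing.
\end{proof}

\begin{lemma}\label{lem:step}
For each $0<g\leq q$ there is $\tau>0$ with the following property. Let
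$\theta,\theta'$ be polygons with $g(\theta)\geq g$ and
$|\theta_j-\theta'_j|<\tau$ for all $j$. If $\theta$ has an adapted
slicing, then so has $\theta'$.
\end{lemma}
\begin{proof}
Let $\Qq$ be adapted to $\theta$, and put $\eta=g/8$. By
Lemma~\ref{lem:estimate} each non-zero semistable $M$ satisfies
$$
|Z_\theta(M)|\geq\sin\frac{\pi g}2,\qquad
|Z_{\theta'}(M)-Z_\theta(M)|\leq
\frac{\pi\tau}{\sin(\pi g/2)}\,|Z_\theta(M)|.
$$
For a suitable $\tau<\eta$, depending only on $g$, (B2) gives a
stability condition $(Z_{\theta'},\Qq')$ such that $\Qq'$ has distance
$<\eta$ from $\Qq$.

Let $0\neq X\in\Pp(\psi)$, and let $M=\iota_{ab}X\in\Qq(\phi)$. Suppose
that $M$ is not semistable for $\Qq'$, and form the triangle
$A\ra M\ra B\ra$ with the first HN factor $A$. Then
$\Imm(Z_{\theta'}(A)/Z_{\theta'}(M))>0$, and $A$ and $B$ lie in
$\Qq(\phi-2\eta,\phi+2\eta)$. By Lemma~\ref{lem:estimate}, the functor
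$\rho_j$ takes the triangle to a short exact sequence in the heart
$\Pp(\phi+\theta_j-\frac12,\phi+\theta_j+\frac12]$. Hence $\rho_jA=0$
for $j\not\equiv a,b$, and $\rho_aA$ is a subobject of the semistable
object $X$. Now~\eqref{eq:chord} shows that
$Z_{\theta'}(A)/Z_{\theta'}(M)=Z(\rho_aA)/Z(X)$ has imaginary part
$\leq0$, a contradiction. So $M$ is semistable. Its phase differs from
$\phi$ by less than $\eta$, and by~\eqref{eq:chord} it has the required
value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:add}]
Starting from Lemma~\ref{lem:start}, finitely many applications of
Lemma~\ref{lem:step} give a slicing $\Qq$ adapted to the regular polygon
$\theta^q$. By~\eqref{eq:spec} its central charge is $Z$, and
by~\eqref{eq:spec} and Lemma~\ref{lem:estimate} it is tight. Let
$\vx\in\LL$ or $\vx=\vz$. Then
$\phi\mapsto\Qq(\phi+q\delta(\vx))(-\vx)$ is again adapted to
$\theta^q$. For $\vx\in\LL$ this holds since $\Pp$ is a Gepner slicing.
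For $\vz$ it follows from Lemma~\ref{lem:flags}(ii) and
$\gamma_{a-1,b-1}=\gamma_{ab}+q$. By uniqueness this slicing
equals~$\Qq$.
\end{proof}

\section{Proofs}\label{sect:proofs}

In this section the characteristic of $k$ is different from $2$ and $3$.

\subsection*{Proof of Lemma~B}
We show that $\MF^\ZZ(S,W)$ has a Gepner slicing.

\underline{Step 1:} For $n=0$, $\LL=\ZZ\vc$ and $W=0$, each object is a
direct sum of objects with a single charge, and taking the charge as the
phase defines a Gepner slicing. Multiplying a form by a non-zero scalar
does not change the category. So Proposition~\ref{prop:add} provides a
Gepner slicing $\Pp$ for each diagonal form $\sum_ja_jx_j^d$ with all
$a_j\neq0$. Here the grading group $\LL$ has generators $\vx_j$ and
relations $d\vx_j=\vc$.

\underline{Step 2:} For such a form define
$F\colon\MF^\ZZ\ra\MF^\LL$ by $(FE)_{\vx}=E_{\delta(\vx)}$. This functor
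preserves spectra and multiplies $Z$ by the order of $\ker\delta$. Its
left adjoint $G$ coarsens the grading, and the unit is the inclusion of
$X$ into $FGX=\bigoplus_{\vx\in\ker\delta}X(\vx)$. By
Proposition~\ref{prop:lift} the preimages of the $\Pp(\phi)$ form a
tight slicing. Since $F(E(1))=(FE)(\vx_1)$, it is a Gepner slicing.

\underline{Step 3:} By polarization, $W$ is a linear combination of
$d$th powers of linear forms. Adding the terms $x_j^d-x_j^d$, we see
that $W$ is the restriction of a diagonal form to a linear subspace. It
therefore remains to pass from a form $W'=W+xg$ in $S[x]$, with Gepner
slicing $\Pp$, to $W$.

Take $F=\sigma_*$ from Lemma~\ref{lem:divisor}. The object $\sigma_*X$
is represented by the tensor product of $S[x]\otimes_SX$ with the
factorization $(x,g)$, since the projection of this product onto $X$ has
contractible kernel. Hence
$$
\spec\sigma_*X=\spec X\cup(\spec X+1-q),\qquad
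Z(\sigma_*X)=(1-\zeta^{-1})Z(X).
$$
The cone of the unit $E\ra E/xE$ is $E(-1)[1]$, and $(-1)[1]$ raises
phases by $1-q>0$. So Proposition~\ref{prop:lift} applies. As
$1-\zeta^{-1}$ has argument $\pi(1-q)/2$, the preimages of the
categories $\Pp(\phi+\frac{1-q}2)$ form a Gepner slicing.~\qed

\subsection*{The mass of a cone}
The cone of a morphism can have much smaller mass than its source and
target. The next result limits this loss for the components of a natural
transformation. It is the source of our lower bounds.

\begin{proposition}\label{prop:cone}
Let $(Z,\Pp)$ be a stability condition on a triangulated category. Let
$(1)$ be an exact autoequivalence which raises phases by $q$ and
multiplies $Z$ by $\zeta$. If $x_E\colon E(-1)\ra E$ is natural in $E$,
then
$$
m(\cone x_E)\geq|1-\zeta|\,m(E).
$$
\end{proposition}
\begin{proof}
Let $\nu(s)$ be the value of $\ell_s$ on the image of $H_s(x_E)$. The
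long exact cohomology sequence gives
\begin{equation}\label{eq:les}
h_s(\cone x_E)=h_s(E)-\nu(s)+h_{s-1}(E(-1))-\nu(s-1).
\end{equation}
Put $u=s+(1+q)/2$. Let $E'\ra E\ra E''\ra$ be the triangle with
$E'\in\Pp({>}u)$ and $E''\in\Pp({\leq}u)$. By naturality, $H_s(x_E)$
maps the image of $H_s(E'(-1))$ into the image of $H_s(E')$. The
quotient of $H_s(E(-1))$ by the former image embeds into $H_s(E''(-1))$.
Therefore $\nu(s)\leq h_s(E')+h_s(E''(-1))$, that is,
$$
\nu(s)\leq\sum_{\phi>u}|Z(E_\phi)|\,w(\phi-s)
+\sum_{\phi\leq u}|Z(E_\phi)|\,w(\phi-s-q).
$$
The integral of the right hand side over $s$ equals
$$
m(E)\Bigl(\int_{(1+q)/2}^1\sin\pi v\,dv+\int_0^{(1-q)/2}\sin\pi v\,dv\Bigr)
=\frac2\pi\Bigl(1-\sin\frac{\pi q}2\Bigr)m(E).
$$
We insert this bound for $\nu$ into~\eqref{eq:les} and integrate.
By~\eqref{eq:crofton} the result is
$m(\cone x_E)\geq2\sin(\pi q/2)\,m(E)$.
\end{proof}

\subsection*{The residue field is semistable}
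Let $W$ be the initial form of $f$. We fix a Gepner slicing $\Pp$ of
$\Cc=\MF^\ZZ(S,W)$. This category is non-zero, since an expression
$W=\sum x_jg_j$ gives the reduced factorization $\bigotimes_j(x_j,g_j)$.
Let $\kappa\in\Cc$ be the factorization $(k\ra0\ra k(d))$.

\begin{lemma}\label{lem:kappa}
The object $\kappa$ is semistable of mass $|1-\zeta|^n$.
\end{lemma}
\begin{proof}
For a reduced matrix factorization $E$ put $KE=E/(x_1,\dots,x_n)E$. This
object arises from $E$ by taking successively the cones of
$x_1,\dots,x_n$. So it is an iterated extension of objects $E(-b)[b]$
with $0\leq b\leq n$, and $Z(KE)=(1-\zeta^{-1})^nZ(E)$. On the other
hand, $KE$ is a direct sum of one copy of $\kappa(a)$ for each summand
$S(a)$ of $E_0$ and one copy of $\kappa(a)[-1]$ for each summand $S(a)$
of $E_1$. Thus $Z(KE)=Z(E)Z(\kappa)$. Taking $E$ non-zero and
semistable, we find $Z(\kappa)=(1-\zeta^{-1})^n$.

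Now let $E$ be the first HN factor of $\kappa$, of phase $\phi$. Since
$\Hom(E,\kappa)\neq0$, the module $E_0$ has a summand $S$. So $\kappa$
is a direct summand of $KE$. Each $E(-b)[b]$ has phase
$\phi+b(1-q)\geq\phi$. Hence $\kappa\in\Pp({\geq}\phi)$, which means
that $\kappa=E$.
\end{proof}

For a graded factorization $E$ of size $r$ we already obtain
$|1-\zeta|^nm(E)\leq m(KE)\leq2r\,m(\kappa)$, that is,
$m(E)\leq2r$. Any HN factor of $E$ then serves as the object $X$ of
Theorem~C. To treat ungraded factorizations we carry out the same
argument on thickenings of the tangent cone.

\subsection*{Passage to the Rees algebra}
Let $T=\bigoplus_{j\in\ZZ}\mm^jt^{-j}$, where $\mm^j=Q$ for $j\leq0$ and
$t$ has degree $-1$. Put $x_j=y_jt^{-1}$ for a regular system of
parameters $y_1,\dots,y_n$ of $Q$. Then $t,x_1,\dots,x_n$ is a regular
sequence which generates the maximal homogeneous ideal, and
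$$
T/tT=S,\qquad T/(x_1,\dots,x_n)=k[t],\qquad T[t^{-1}]=Q[t,t^{-1}].
$$
The element $\tilde f=ft^{-d}$ has degree $d$ and reduces to $W$ modulo
$t$. From now on $\sigma^*$ and $\sigma_*$ refer to the element $t$. Let
$\Tt$ be the closure of $\sigma_*\Cc$ under extensions in
$\MF^\ZZ(T,\tilde f)$. It is a triangulated subcategory. Let $\Qq(\phi)$
be the closure of $\sigma_*\Pp(\phi)$ under extensions. For $Y\in\Tt$ we
put $Z(Y)=Z(\sigma^*Y)/(1-\zeta)$. The triangle
$X(1)[1]\ra\sigma^*\sigma_*X\ra X\ra$ of Lemma~\ref{lem:divisor} gives
\begin{equation}\label{eq:restrict}
Z(\sigma_*X)=Z(X),\qquad
\sigma^*\Qq(\phi)\subseteq\Pp[\phi,\phi+1+q].
\end{equation}

\begin{proposition}\label{prop:rees}
The pair $(Z,\Qq)$ is a stability condition on $\Tt$, and the degree
shift raises its phases by $q$.
\end{proposition}
\begin{proof}
Let $X\in\Pp(\phi)$ and $X'\in\Pp(\psi)$ with $\phi>\psi$. The groups
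$\Hom(X,X')$, $\Hom(X(1)[1],X')$ and $\Hom(X(1),X')$ vanish. By the
above triangle, $\Hom(\sigma_*X,\sigma_*X')=0$, and the map
\begin{equation}\label{eq:onto}
\Hom(X,X'[1])\ra\Hom(\sigma_*X,\sigma_*X'[1])
\end{equation}
is surjective. It remains to construct HN filtrations.

Each $Y\in\Tt$ has a filtration with factors
$\sigma_*X_1,\dots,\sigma_*X_l$, where $0\neq X_a\in\Pp(\phi_a)$. We call
$\phi\mapsto\sum_{\phi_a=\phi}|Z(X_a)|$ its \emph{weight}. Fix one such
filtration. We only admit filtrations whose sum $\sum_a|Z(X_a)|$ is at
most that of the fixed one, and whose phases lie between its extreme
phases. Since $Z$ takes values in a lattice, only finitely many weights
occur. We order them by comparing values at the largest $\phi$ where
they differ. Among the filtrations of least weight we choose one with
the fewest pairs $a<b$ such that $\phi_a<\phi_b$.

Suppose that $\phi_a<\phi_{a+1}$. By~\eqref{eq:onto}, the subquotient
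formed by these two factors is $\sigma_*X$ for a triangle
$X_a\ra X\ra X_{a+1}\ra$ in $\Cc$. Replacing $X_a,X_{a+1}$ by the HN
factors of $X$ gives another admitted filtration. Taking cohomology in
the heart $\Pp[\phi_{a+1},\phi_{a+1}+1)$, we see that the HN factor of
$X$ of phase $\phi_{a+1}$, possibly zero, is a subobject of $X_{a+1}$.
If it is a proper subobject, the weight has decreased. Otherwise the
triangle splits and we have merely interchanged $X_a$ and $X_{a+1}$.
Both cases contradict our choice. So $\phi_1\geq\dots\geq\phi_l$, and
collecting factors of equal phase gives an HN filtration.
\end{proof}

\subsection*{Proof of Theorem~C}
Let $E=(\alpha,\beta)$ be the given factorization of $f$. After removing
trivial summands we may assume that its entries lie in $\mm$ and that
$r\geq1$. Let $m_0$ be the least non-zero value of $|Z|$ on objects of
$\Cc$. We have to show that $m_0\leq2r$. Note that each non-zero
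semistable object of $\Tt$ has mass at least $m_0$.

\underline{Step 1:} The pair $(\alpha,t^{-d}\beta)$ is a graded matrix
factorization of $\tilde f$ over $T[t^{-1}]$. It is the localization of
the factorization over $T$ with components $T^r+t^{-d}\beta T^r$ and
$T^r$. Let $P$ be a matrix factorization over $T$ representing the
latter. For $N\geq1$ we put
$$
Y_N=P/t^NP,\qquad K_N=Y_N/(x_1,\dots,x_n)Y_N.
$$
Both objects lie in $\Tt$, and $K_N$ arises from $Y_N$ by taking
successively the cones of $x_1,\dots,x_n$. We estimate $m(Y_N)$ from
both sides. All constants below are independent of~$N$.

\underline{Step 2:} We claim that $m(Y_N)\leq2rN+O(1)$. The quotient
$P/(x_1,\dots,x_n)P$ is a periodic complex of graded free
$k[t]$-modules. After inverting $t$ it is homotopy equivalent to
$(E/\mm E)[t,t^{-1}]$, which has total rank $2r$ and zero differential.
So it is a direct sum of $2r$ complexes of rank one and of finitely many
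complexes $t^b\colon k[t]\ra k[t]$, suitably shifted.

Modulo $t^N$, a summand of rank one has a filtration with factors
$\sigma_*\kappa(N-1),\dots,\sigma_*\kappa(1),\sigma_*\kappa$, up to a
fixed suspension and degree shift. By Lemma~\ref{lem:kappa} this is its
HN filtration. Modulo $t^N$, a summand $t^b$ is an extension of its two
cohomology modules, which have length at most $b$. Hence
$m(K_N)\leq(2rN+O(1))\,|1-\zeta|^n$. Applying
Proposition~\ref{prop:cone} $n$ times in $\Tt$ gives
$m(K_N)\geq|1-\zeta|^nm(Y_N)$, and the claim follows.

\underline{Step 3:} Choose $C$ such that all phases of $\sigma^*P$ lie
in $[-C,C]$. We claim that if $Y_N$ has a phase
$\phi\in[C+1,qN-C]$, then it also has a phase in $[\phi-q,\phi)$.

Otherwise there is a triangle $Y'\ra Y_N\ra Y''\ra$, where $Y'$ has
least phase $\phi$ and $Y''\in\Qq({<}\phi-q)$. There is a non-zero
morphism $Y'\ra\sigma_*X$ with $X\in\Pp(\phi)$. By adjunction
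and~\eqref{eq:restrict}, the least phase of $\sigma^*Y'$ is $\phi$. Also
by~\eqref{eq:restrict}, all phases of $\sigma^*Y''[-1]$ are $<\phi$. For
$s$ slightly smaller than $\phi$, the non-zero object $H_s(\sigma^*Y')$
therefore embeds into $H_s(\sigma^*Y_N)$. Thus $\sigma^*Y_N$ has a phase
in $(\phi-1,\phi+1)$. But $Y_N$ is the cone of $t^N\colon P(N)\ra P$, so
that
$$
\sigma^*Y_N\cong\sigma^*P\oplus\sigma^*P(N)[1].
$$
This object has no phase in $(C,qN+1-C)$, a contradiction.

\underline{Step 4:} By Step~2 there is a constant $\phi_0$ such that
$\phi_0+qa$ is a phase of $K_N$ for each $0\leq a<N$. Now $K_N$ is an
iterated extension of objects $Y_N(-b)[b]$ with $0\leq b\leq n$. So
$H_s(K_N)\neq0$ implies that $Y_N$ has a phase in $(s-n,s+1]$. It
follows that for some constant $C'$ and all large $N$, the object $Y_N$
has a phase in $[qN-C',qN-C]$. Starting from this phase and applying
Step~3 repeatedly, we find at least $N-O(1)$ distinct phases of $Y_N$.
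Together with Step~2 we obtain
$$
m_0\,(N-O(1))\leq m(Y_N)\leq2rN+O(1).
$$
Letting $N$ tend to infinity gives $m_0\leq2r$.~\qed

\subsection*{Divisibility and proof of Theorem~A}
For a finitely generated graded $S$-module $M$ with Hilbert series
$H_M(u)$, let $\chi(M)\in\ZZ[\zeta]$ be the value of the Laurent
polynomial $(1-u)^nH_M(u)$ at $u=\zeta^{-1}$. Then $\chi$ is additive on
exact sequences, $\chi(S(a))=\zeta^a$ and $\chi(M(d))=\chi(M)$. If the
support of $M$ has codimension at least $c$, then $(1-\zeta)^c$ divides
$\chi(M)$.

Let $X$ be as in Theorem~C, and put $c=c(W)$. The $S$-linear
endomorphisms of $X_0\oplus X_1$ form a periodic complex
$G_0\ra G_1\ra G_0(d)$ with
$$
\chi(G_0)-\chi(G_1)=Z(X)\overline{Z(X)}.
$$
The left hand side does not change if we replace $G_0$ and $G_1$ by the
cohomology modules. Differentiating $\alpha\beta=\beta\alpha=W$ shows
that these modules are annihilated by the partial derivatives of $W$.
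Hence $(1-\zeta)^c$ divides $Z(X)\overline{Z(X)}$. The ideal $(1-\zeta)$
of $\ZZ[\zeta]$ is prime and invariant under conjugation. So
$(1-\zeta)^{\lceil c/2\rceil}$ divides $Z(X)$. Since $Z(X)\neq0$, we
conclude that
$2r\geq|Z(X)|\geq|1-\zeta|^{\lceil c/2\rceil}$.~\qed

\medskip
The last step shows why we need $d\leq4$. For $d=6$ the element
$1-\zeta$ is a unit, and for the other $d\geq5$ the ring $\ZZ[\zeta]$ is
dense in $\CC$.

\section{Applications}\label{sect:applications}

We keep the assumptions of Theorem~A and write
$B=(2\sin(\pi/d))^{\lceil c(W)/2\rceil}$.

\subsection*{Cohen-Macaulay modules and vector bundles}

\begin{corollary}
Let $R=Q/(f)$.
\begin{enumerate}
\item[(i)] If $R$ is a domain, each non-free maximal Cohen-Macaulay
$R$-module has rank at least $B/2d$.
\item[(ii)] If a finitely generated $R$-module has infinite projective
dimension, then the sum of its Betti numbers over $Q$ is at least $B$.
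\item[(iii)] On a smooth cubic in $\PP^{n-1}$, $n\geq3$, each vector
bundle without intermediate cohomology of rank $<3^{n/4}/6$ is a direct
sum of line bundles $\mathcal{O}(a)$. On a smooth quartic the same holds
for rank $<2^{n/4}/8$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) After removing free summands, the module is the cokernel of $\alpha$
for a factorization of size $r\geq1$ with entries in $\mm$. If its rank
is $\rho$, then $\det\alpha$ is a unit times $f^\rho$. Comparing orders
gives $r\leq d\rho$.

(ii) By~\cite[Section~7]{Ei}, the minimal $Q$-free resolution together
with a system of higher homotopies forms a matrix factorization. Its
total rank is the sum of the Betti numbers. It describes the tail of an
$R$-free resolution of the module, so it is not trivial.

(iii) Apply (i) to the module of twisted global sections, localized at
the origin.
\end{proof}

\subsection*{Size and strength}
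The \emph{strength} of $W$ is the least $s$ such that
$W=\sum_{j=1}^sg_jh_j$ with forms $g_j,h_j$ of positive degree. It
determines the logarithm of the minimal size up to a bounded factor.

\begin{corollary}
Let $k$ be algebraically closed, let $W$ have strength $s$, and let $r$
be the least size of a non-trivial matrix factorization of $W$ over
$k[[x_1,\dots,x_n]]$. Then $3^{s/4}\leq2r\leq2^s$ for $d=3$, and
$2^{s/8}\leq2r\leq2^s$ for $d=4$.
\end{corollary}
\begin{proof}
The upper bound comes from $\bigotimes_j(g_j,h_j)$. For the lower bound
it suffices to show that $s\leq\lfloor d/2\rfloor c$, where $c=c(W)$. We
use an argument going back to Schmidt, compare~\cite{KLP}. Let $p$ be a
general point of a component of codimension $c$ of the singular locus.
Then $W(p+x)=\sum_{a,b}g_ag_bh_{ab}$ with power series $h_{ab}$ and
$g_1,\dots,g_c$, where the $g_a$ have no constant term. The part of
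degree $d$ of the left hand side is $W(x)$. So $W$ lies in the ideal
generated by the homogeneous parts of degree $\leq d/2$ of the $g_a$.
\end{proof}

\subsection*{Forms with indeterminate coefficients}
Since Theorem~C holds over arbitrary fields of characteristic
$\neq2,3$, arithmetic information on $Z$ improves the bound.

\begin{corollary}\label{cor:generic}
Let $n\geq2$. Assume that $k$ is the field of rational functions, over a
subfield $k_0$, in the $\binom{n+d-1}{d}$ coefficients of $W$. Then each
non-trivial matrix factorization of $f$ satisfies $2r\geq3^{n/2}$ for
$d=3$, and $2r\geq2^{n/2}$ for $d=4$. In particular, the conjectured
inequality~\eqref{eq:BGS} holds if $d=3$, and if $d=4$ and $n$ is even.
\end{corollary}
\begin{proof}
The projective hypersurface defined by $W$ is the generic fibre of the
universal hypersurface, which is a vector bundle over
$\PP^{n-1}_{k_0}$. By homotopy invariance and localization, its
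Grothendieck group of coherent sheaves is generated by the
$\mathcal{O}(a)$. So the Grothendieck group of graded $S/(W)$-modules is
generated by the degree shifts of $S/(W)$ and of $k$. We have
$\chi(S/(W))=0$ and $\chi(k)=(1-\zeta^{-1})^n$. Hence $(1-\zeta)^n$
divides $Z(X)=-\chi(\operatorname{coker}\alpha)$ for each graded matrix
factorization $X$. Now apply Theorem~C.
\end{proof}

\appendix
\section{Lifting of slicings}\label{sect:appendix}

The following is a variant of a theorem of
Polishchuk~\cite[Theorem~2.1.2]{Po}. The use of spectra allows us to
avoid infinite direct sums. For an object of a finite product of
categories $\MF^\LL(S,W)$, the spectrum is the union of the spectra of
its components.

\begin{proposition}\label{prop:lift}
Let $\Dd$ be a category of the form $\MF^\LL(S,W)$, and let $\Cc$ be a
finite product of such categories with a tight slicing $\Pp$. Let
$F\colon\Dd\ra\Cc$ be an exact functor with a left adjoint $G$. Assume
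the following.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that for all $E\in\Dd$ each
member of $\spec E$ has distance at most $C$ from a member of
$\spec FE$, and conversely.
\item[(b)] For all $\phi$ and all $U\in\Pp({>}\phi)$, the cone $U^+$ of
the unit $U\ra FGU$ lies in $\Pp({>}\phi)$.
\end{enumerate}
Then the categories $\{E\mid FE\in\Pp(\phi)\}$ form a tight slicing of
$\Dd$.
\end{proposition}
\begin{proof}
Fix $\phi$ and $E\in\Dd$. Let $U_0\ra FE\ra V\ra$ be the triangle with
$U_0\in\Pp({>}\phi)$ and $V\in\Pp({\leq}\phi)$. We construct morphisms
$E=E_0\ra E_1\ra\cdots$ and triangles $U_l\ra FE_l\ra V\ra$ with
$U_l\in\Pp({>}\phi+l)$, compatible with the maps to $V$. Let $E_{l+1}$
be the cone of the adjoint morphism $GU_l\ra E_l$. The octahedral axiom
for $U_l\ra FGU_l\ra FE_l$ gives a triangle
$$
U_l^+\ra V\ra FE_{l+1}\ra U_l^+[1].
$$
Its first morphism vanishes by (b), so we may take $U_{l+1}=U_l^+[1]$.

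\underline{Vanishing of morphisms:} Assume that $V=0$ and that
$FB\in\Pp({\leq}\phi)$. Since $\Hom(GU_l,B)=0$ for all $l$, each
morphism $E\ra B$ factors through each $E_l$. By tightness, (S1) and
(a), the spectrum of $E_l$ lies above that of $B$ for large $l$. So
$\Hom(E,B)=0$ by (S2).

\underline{Filtrations:} For arbitrary $E$, the spectrum of $E_l$
consists of a part in a fixed bounded interval and a part which moves to
$+\infty$ with $l$. For large $l$ let $E'\ra E_l\ra B\ra$ be the
corresponding triangle from (S3). By (a) and (S2), there are no non-zero
morphisms from $U_l$, $U_l[1]$, $FE'$ or $FE'[1]$ to $V$ or $FB$. Hence
$$
\Hom(V,L)\cong\Hom(FE_l,L)\cong\Hom(FB,L)\qquad\text{for }L=V,\ FB.
$$
So the morphisms $FE_l\ra V$ and $FE_l\ra FB$ are isomorphic. Complete
the composition $E\ra E_l\ra B$ to a triangle $A\ra E\ra B\ra$. Then
$FA\cong U_0$ and $FB\cong V$. By (a), the functor $F$ annihilates no
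non-zero object. Induction on the number of phases of $FE$ now gives an
HN filtration of $E$. Tightness follows from (a).
\end{proof}

\end{document}
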